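\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}[section]

\newcommand{\E}{\mathrm{E}}
\newcommand{\var}{\mathrm{var}}
\newcommand{\bias}{\mathrm{bias}}
\newcommand{\rem}{\mathrm{rem}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}

\title{Optimal bias reduction for estimating functions\\ through complex weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct estimators from unbiased estimating functions whose bias is as small as the smoothness of those functions permits. A truncated series solution of the estimating equations is averaged over random complex weights with mean one and vanishing higher moments. The $n$ contributions are independent but need not be identically distributed, and only second moments of them and of their derivatives are required. For analytic estimating functions with $p\le cn$ parameters, the bias is $O(e^{-cn})$ and every contrast is within $O(\sqrt p/n)$, in root mean square, of the usual linear term. Hence, Wald inference is valid whenever $p=o(n)$. With $m\ge3$ derivatives, the bias has order $\{p\min(1,p/\log n)/n\}^{m/2}$ and inference is valid when $p=o(n^{1-1/m})$. Gevrey classes are also covered, and we prove matching lower bounds in every case. One consequence is efficient estimation of a logistic regression coefficient for all $p=o(n)$, with an unknown sub-Gaussian covariate distribution and no sparsity.
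\end{abstract}

\section{Introduction}

\subsection{Bias reduction methods}

An $M$-estimator based on $n$ independent observations typically has bias of order $n^{-1}$. Firth (1993) removes the leading term in correctly specified likelihood models. Kosmidis and Lunardon (2024) remove it for general estimating functions, using only derivatives of the contributions. Their reduced-bias $M$-estimators (RB$M$-estimators) have bias $O(n^{-3/2})$ and the limiting distribution of the $M$-estimator. That theory keeps the number $p$ of parameters fixed, and its authors leave high-dimensional models as an open problem.

For fixed $p$ and identically distributed observations, any polynomial order of bias is available given enough derivatives and moments, through the iterated bootstrap (Hall and Martin, 1988) or analytic corrections (Withers and Nadarajah, 2010). Sch\"afer (2024) obtains superalgebraic rates for band-limited functionals. Related higher-order constructions include the influence functions of Robins et al.\ (2008), their extension to implicitly defined treatment parameters in Zhang et al.\ (2026), and the orthogonal moment functions of Bonhomme et al.\ (2026).

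When $p$ grows, bias determines whether inference is possible at all. For general estimating functions, the widest range known to us is that of Lin et al.\ (2024). They show that plug-in estimation can break down at $p\approx n^{1/2}$, and that the jackknife works up to $p\approx n^{2/3}$ under exponential-type tail conditions.

More is known for a functional of a mean, or of a parameter that has a good preliminary estimator. With $m$ derivatives, the minimax rate is then $n^{-1/2}+(p/n)^{m/2}$; see Nemirovski (2000), Koltchinskii and Zhilova (2021), Zhou et al.\ (2021) and Koltchinskii and Li (2023). The closest work to ours is Chang and Kuchibhotla (2026), who treat means in Banach spaces. They prove asymptotic normality for Gevrey functionals of order $\gamma$ when the effective dimension is $o(n/\log^{2\gamma}n)$, and for least-squares projection parameters when $p=o(n/\log^2n)$. Liu et al.\ (2026) treat related bilinear forms for $p=O(n/\log^3n)$. Results with $p$ proportional to $n$ have relied on special models and designs (see, for example, Sur and Cand\`es, 2019; Lu, 2026). Table~\ref{tab:methods} summarizes the comparison.

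\begin{table}[t]
\centering\small
\caption{Dimensions for which asymptotically normal, root-$n$ consistent estimation of a contrast has been established. The range for the jackknife is up to logarithmic factors.}
\label{tab:methods}
\medskip
\begin{tabular}{lll}
\toprule
Method & Setting & Dimension\\
\midrule
RB$M$-estimation & estimating functions & fixed\\
Jackknife & estimating functions & $n^{2/3}$\\
Chang and Kuchibhotla (2026) & Gevrey functional of a mean & $o(n/\log^{2\gamma}n)$\\
 & least-squares projection & $o(n/\log^2n)$\\
\midrule
Complex weights & estimating functions, $m$ derivatives & $o(n^{1-1/m})$\\
 & estimating functions, Gevrey, $\gamma>1$ & $cn/\log^{2\gamma-2}n$\\
 & estimating functions, analytic & $o(n)$\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Complex-weighted $M$-estimation}

The present work determines how small the bias can be, and how large $p$ can be, for general estimating functions of given smoothness. The method multiplies the contributions by independent complex weights with $\E w=1$ and $\E w^k=0$ for $k\ge2$, solves the weighted equations by a truncated series, and averages over the weights.

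Expanding around a pilot estimate and estimating the resulting polynomial without bias is an established idea, used in much of the work above. Complex noise was used for unbiased estimation in Gaussian models by Stefanski (1989). Our contribution is the representation through weights and the analysis that it allows. The first two moments of the estimator are exactly those that it would have with Gaussian contributions. In that Gaussian problem, the weighted equations are a small perturbation of the population equations on a complex ball, so all orders of the expansion can be bounded together. This removes tail conditions and logarithmic losses, and it does not need identically distributed observations.

Section~\ref{sec:setting} gives the setting and assumptions. Section~\ref{sec:method} defines the estimator and proves the main bounds, and Section~\ref{sec:inference} turns them into inference. Section~\ref{sec:lower} shows that the bounds are optimal. Section~\ref{sec:regression} treats least-squares, Poisson and logistic regression, and Section~\ref{sec:discussion} discusses what remains open. The remaining proofs are in the Supplementary Material that follows.

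\section{Modelling setting and assumptions}
\label{sec:setting}

\subsection{Estimating functions}

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $\|X\|_q=(\E|X|^q)^{1/q}$. The target $\bar\theta$ lies in the closed unit ball $\Theta$ of $\mathbb R^p$; any other ball can be rescaled to this one. The contributions $\psi^1,\dots,\psi^n$ are independent random maps from $\{|\theta|\le2\}$ to $\mathbb R^p$, which are $m\ge2$ times continuously differentiable. Put
\[
F_i=\E\psi^i,\qquad F=\frac1n\sum_iF_i,\qquad J=-\nabla F(\bar\theta),\qquad
\Lambda=J^{-1}\frac1n\sum_i\psi^i(\bar\theta).
\]
In the classical theory, $\Lambda$ is the leading term in the error of the $M$-estimator. We assess an estimator $T$ by its bias and by its remainder after that term:
\[
\bias(T)=|\E T-\bar\theta|,\qquad
\rem(T)=\sup_{|a|=1}\|a^\top(T-\bar\theta-\Lambda)\|_2 .
\]
These are exact moments, not moments of a truncated expansion. A smooth functional $\tau(\bar\theta)$ is covered by appending the equation $\tau(\theta)-\theta_{p+1}=0$.

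\subsection{Assumptions}

Smoothness is measured in mean square. With $u,v_1,\dots,v_k$ ranging over unit vectors, let
\[
M_k=\sup_{|\theta|\le2}\ \sup_{u,v_1,\dots,v_k}
\Big[\frac1n\sum_i\E\{u^\top\nabla^k\psi^i(\theta)[v_1,\dots,v_k]\}^2\Big]^{1/2}.
\]
For known $L\ge1$ and $\rho\in(0,1]$, we assume the following.
\begin{enumerate}
\item[A1.] $\beta:=\sup_{|u|=1}[n^{-1}\sum_i\{u^\top F_i(\bar\theta)\}^2]^{1/2}\le n^{-1/2}$.
\item[A2.] $|F(\theta)-F(\bar\theta)|\ge|\theta-\bar\theta|/L$ for all $\theta\in\Theta$.
\item[A3.] $M_0\le L$, $M_1\le L$, and $M_k\le L\,k!\,\rho^{2-k}$ for $2\le k\le m$.
\end{enumerate}
The usual case of unbiased contributions is $\beta=0$. Assumptions A2 and A3 give $\|J\|\le L$ and $\|J^{-1}\|\le L$. We use two families of classes, each of which requires $\beta=0$ and A2:
\[
\cC_m:\ M_k\le L\ \ (k\le m),\qquad\qquad
\cG_\gamma:\ M_k\le L^{k+1}k!^\gamma\ \ (k\ge0),\quad\gamma\ge1 .
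\]
The class $\cG_1$ is the analytic class. Positive constants $c$ and $C$ may change from line to line. They depend only on $L$ and, in statements about a class, on its index. They never depend on $n$ or $p$.

\section{Complex-weighted estimating equations for bias reduction}
\label{sec:method}

\subsection{Complex weights}

Let $\Phi$ have density $(1+\cos\varphi)/(2\pi)$ on $[-\pi,\pi]$, and let $w_1,\dots,w_n$ be independent copies of $2e^{\mathrm i\Phi}$, independent of the data. Then
\[
|w_i|=2,\qquad \E w_i=1,\qquad \E w_i^k=0\quad(k\ge2).
\]
Write $\E_w$ for the average over the weights. Applied to a polynomial in $w$, it returns the sum of the coefficients of the square-free monomials. So, for a polynomial $P$ and vectors $\phi^1,\dots,\phi^n$, the quantity $\E_wP(\sum_iw_i\phi^i)$ is affine in each $\phi^i$ separately. If the $\phi^i$ are independent with finite second moments, any such separately affine function has two properties.
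\begin{enumerate}
\item[W1.] Its expectation is its value at $\E\phi^1,\dots,\E\phi^n$.
\item[W2.] Its second moment depends only on the means and covariances of the $\phi^i$.
\end{enumerate}
Property W2 is the elementary fact behind invariance principles for multilinear forms (Mossel et al., 2010). Property W1 explains the reduction of bias, because when $\beta=0$ the function $\sum_iw_iF_i$ vanishes at $\bar\theta$ for every $w$.

The weights also recover RB$M$-estimation. Let $\hat\theta(w)$ solve $\sum_iw_i\psi^i(\theta)=0$, let $\hat\theta$ be its value at $w=(1,\dots,1)$, and put $j=-\sum_i\nabla\psi^i(\hat\theta)$. Since $\E(w_i-1)^2=-1$, the second-order Taylor polynomial of $\hat\theta(w)$ at $(1,\dots,1)$ has average
\[
\hat\theta-j^{-1}\sum_i\Big\{\nabla\psi^i\,j^{-1}\psi^i+\frac12\sum_l\nabla^2\psi^l[j^{-1}\psi^i,j^{-1}\psi^i]\Big\},
\]
with all terms evaluated at $\hat\theta$. This is the explicit RB$M$-estimator of Kosmidis and Lunardon (2024).

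\subsection{The estimator}

We need pilot estimates of $\bar\theta$ and $J^{-1}$. They are constructed in Section~\ref{sup:pilot}.

\begin{lemma}
\label{lem:pilot}
Under A1--A3 there are statistics $\theta_0\in\Theta$ and $H$, with $\|H\|\le L$, such that
\[
\big\|\,|\theta_0-\bar\theta|+\|I-HJ\|\,\big\|_q\le C\{(p+q)/n\}^{1/2}\qquad(q\ge1).
\]
\end{lemma}

For a polynomial map $g$ of $\mathbb C^p$, the equation $z=tg(z)$ has a unique formal solution $\sum_{k\ge1}z_k(g)t^k$, which is found recursively from $z_1(g)=g(0)$. Each $z_k$ is a real homogeneous polynomial of degree $k$ in the coefficients of $g$. For $K\ge1$, put $P_K=z_1+\dots+z_K$.

Draw independent Bernoulli$(1/2)$ variables $\epsilon_1,\dots,\epsilon_n$. The contributions $2\epsilon_i\psi^i$ have means $F_i$ and satisfy A1--A3 with $2L$ in place of $L$. Compute $\theta_0$ and $H$ from them. From the other half of the sample, form
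\[
\phi^i(z)=2(1-\epsilon_i)\sum_{k=0}^{m-1}\frac{\nabla^k\psi^i(\theta_0)[z,\dots,z]}{k!},\qquad
g_w(z)=z+H\,\frac1n\sum_iw_i\phi^i(z),
\]
and set
\begin{equation}
\label{eq:estimator}
\theta^*=\theta_0+\E_wP_K(g_w).
\end{equation}
The statistic $\theta^*$ is real. The estimator $\tilde\theta$ is the average of $\theta^*$ and its counterpart with the two halves exchanged. Averaging also over $\epsilon$ gives a non-randomized estimator, which obeys the same bounds by Jensen's inequality. Section~\ref{sup:compute} shows how to compute \eqref{eq:estimator} in polynomial time, given the pilots, when $m$ and $K$ are $O(\log n)$.

\subsection{Bias and remainder}

\begin{theorem}
\label{thm:main}
There are $c$ and $C$, depending only on $L$, such that under A1--A3 and $p+K\le cn\rho^2$,
\[
\bias(\tilde\theta)\le Cb,\qquad \rem(\tilde\theta)\le C\Big(\frac{\sqrt p}{n}+b\Big),
\qquad\text{where}\quad
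b=\beta+\Big\{\frac{C(p+m)}{n\rho^2}\Big\}^{m/2}+2^{-K}.
\]
\end{theorem}

The proof uses one deterministic lemma.

\begin{lemma}
\label{lem:fixed}
Let $g$ be a polynomial map of $\mathbb C^p$ with $|g(0)|\le\Gamma r$ and $\|\nabla g(z)\|\le\Gamma$ for $|z|\le r$. For complex $t$ with $|t|\le1/(2\Gamma)$, the equation $z=tg(z)$ has a unique solution $\zeta(t)=\sum_kz_k(g)t^k$ in that ball, and $|z_k(g)|\le r(2\Gamma)^k$. The derivative of $z_k$ at $g$ in the direction $h$ is
\begin{equation}
\label{eq:cauchy}
z_k'(g)h=\frac1{2\pi\mathrm i}\oint_{|t|=1/(2\Gamma)}t^{-k}\{I-t\nabla g(\zeta(t))\}^{-1}h(\zeta(t))\,dt .
\end{equation}
\end{lemma}

\begin{proof}
The map $tg$ sends the ball into itself and is a $1/2$-contraction there. By the implicit function theorem, its fixed point is holomorphic in $t$ and in the coefficients of $g$, with derivative $t\{I-t\nabla g(\zeta)\}^{-1}h(\zeta)$ in the direction $h$. Apply Cauchy's formula in $t$.
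\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By symmetry, it suffices to treat $\theta^*$, with $\Lambda$ replaced by $\Lambda^*=J^{-1}n^{-1}\sum_i2(1-\epsilon_i)\psi^i(\bar\theta)$. Let $\cF$ be generated by $\epsilon$ and by those $\psi^i$ with $\epsilon_i=1$. Given $\cF$, the pilots are fixed and the $\phi^i$ are independent. Write
\[
f_i=\E(\phi^i\mid\cF),\qquad \xi_i=\phi^i-f_i,\qquad f=\frac1n\sum_if_i,\qquad \bar z=\bar\theta-\theta_0 .
\]
Fix a unit vector $a$ and define
\[
R=\E_wR_w,\qquad R_w=a^\top P_K(g_w)-a^\top J^{-1}\frac1n\sum_iw_i\xi_i(0).
\]
By W1, $\E(\theta^*\mid\cF)$ is unchanged if every $\xi_i$ is replaced by zero. By W1 and W2, $\var(R\mid\cF)$ is unchanged if the $\xi_i$ are replaced by conditionally independent, centred Gaussian polynomial maps with the same covariances. Step 1 holds after either replacement.

\medskip\noindent\emph{Step 1: the weighted equations.}
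For a complex-linear functional $\lambda$ on polynomial maps, define a seminorm by
\[
[\lambda]^2=\frac1n\sum_i\E\{|\lambda(\phi^i)|^2\mid\cF\}.
\]
It dominates the same expression with $f_i$ or $\xi_i$ in place of $\phi^i$. Splitting a complex vector into real and imaginary parts costs a factor $\sqrt2$. So, for $|z|\le\rho/4$ and complex unit vectors $u,v,v'$, summing the Taylor series with A3 shows that
\begin{equation}
\label{eq:semi}
h\mapsto u^\top h(z),\quad h\mapsto u^\top\nabla h(z)v,\quad h\mapsto u^\top\nabla^2h(z)[v,v']
\quad\text{have seminorm at most }C.
\end{equation}
For example, the last is at most $C\sum_{k\ge2}k(k-1)(\sqrt2|z|/\rho)^{k-2}$.

We have $g_w(z)=z+H\{f(z)+N(z)\}$, where
\[
N=\frac1n\sum_i(w_i-1)f_i+\frac1n\sum_iw_i\xi_i .
\]
Given $\cF$, the variable $\lambda(N)$ is sub-Gaussian with parameter $Cn^{-1/2}[\lambda]$. For the first sum this is Hoeffding's lemma, and the second sum is Gaussian given $w$. By \eqref{eq:semi}, the process $u^\top\nabla N(z)v$, indexed by a product of balls in $\mathbb R^{6p}$, has sub-Gaussian increments with parameter $Cn^{-1/2}$ times Euclidean distance. Dudley's inequality with tails (Vershynin, 2018, Theorem 8.1.6) bounds the supremum of such a process by $Cn^{-1/2}(\sqrt p+x)$ with probability at least $1-2e^{-x^2}$. It applies also to $u^\top N(0)$ and, unconditionally, to the Rademacher process $n^{-1}\sum_i(1-2\epsilon_i)u^\top\nabla F_i(\bar\theta)v$. Together with Lemma~\ref{lem:pilot} and A1, this shows that
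\[
\Delta=\beta+|\bar z|+\|I-HJ\|+\Big\|\frac1n\sum_i(1-2\epsilon_i)\nabla F_i(\bar\theta)\Big\|
+|N(0)|+\sup_{|z|\le\rho/4}\|\nabla N(z)\|
\]
satisfies $\|\Delta\|_q\le C\{(p+q)/n\}^{1/2}$ for all $q\ge1$.

The bounds on $M_1$ and $M_2$ give $|f(0)|\le C(\beta+|\bar z|)$ and $\|\nabla f(0)+J\|\le C\Delta$. By \eqref{eq:semi}, $\|\nabla f(z)-\nabla f(0)\|\le C|z|$. Hence, for some $C_1\ge1$,
\begin{equation}
\label{eq:g}
|g_w(0)|\le C_1\Delta,\qquad \|\nabla g_w(z)\|\le C_1(\Delta+|z|)\quad(|z|\le\rho/4).
\end{equation}
Put $r=\rho/(16C_1)$ and $\Gamma=C_1(r+\Delta/r)$. Then Lemma~\ref{lem:fixed} applies to $g_w$, and $|\bar z|\le\Gamma r$. If $c$ is small enough, $\|\Gamma\|_{2K}\le1/8$, and so
\begin{equation}
\label{eq:Gamma}
\|(4\Gamma)^K\|_2\le2^{-K}.
\end{equation}
We shall use the elementary bounds
\begin{equation}
\label{eq:geom}
\sum_{k>K}(2\Gamma)^{k-1}\le2(4\Gamma)^K\ \text{ if }\Gamma\le\tfrac14,\qquad
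\sum_{k=0}^K(2\Gamma)^k\le2(4\Gamma)^K\ \text{ if }\Gamma>\tfrac14 .
\end{equation}

\medskip\noindent\emph{Step 2: the conditional bias.}
Take $\xi_i=0$. If $\Gamma\le1/4$, let $\zeta=\zeta(1)$ be the fixed point of $g_w$. Then $|P_K(g_w)-\zeta|\le C(4\Gamma)^K$ by \eqref{eq:geom}. By the contraction property,
\[
|\zeta-\bar z|\le2|g_w(\bar z)-\bar z|=2\Big|H\frac1n\sum_iw_if_i(\bar z)\Big|
\le C\Big(\beta+\frac{M_m|\bar z|^m}{m!}\Big).
\]
The last inequality holds because $f_i(\bar z)$ equals $2(1-\epsilon_i)F_i(\bar\theta)$ up to a Taylor remainder; we used $|w_i|=2$ and the Cauchy--Schwarz and Minkowski inequalities. If $\Gamma>1/4$, then $|P_K(g_w)|+|\bar z|\le C(4\Gamma)^K$ by \eqref{eq:geom}. In both cases,
\[
|P_K(g_w)-\bar z|\le C\{\beta+(|\bar z|/\rho)^m+(4\Gamma)^K\}.
\]
Average over $w$, and use \eqref{eq:Gamma} and Lemma~\ref{lem:pilot} with $q=2m$. This gives
\begin{equation}
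\label{eq:condbias}
\|\E(\theta^*\mid\cF)-\bar\theta\|_2\le Cb,
\end{equation}
and hence the bound on the bias.

\medskip\noindent\emph{Step 3: the conditional variance.}
Take the $\xi_i$ to be Gaussian, and write each as a linear image of a standard normal vector. The derivative of $R_w$ with respect to $\xi_i$ is $n^{-1}w_i\lambda_w$, where
\[
\lambda_w(h)=a^\top\sum_{k=1}^Kz_k'(g_w)(Hh)-a^\top J^{-1}h(0).
\]
So the gradient of $R_w$ in the standard normal coordinates has squared norm at most $4[\lambda_w]^2/n$. The Gaussian Poincar\'e inequality, $\var\,R\le\E|\nabla R|^2$, and Jensen's inequality give
\[
\var(R\mid\cF)\le\frac4n\E([\lambda_w]^2\mid\cF).
\]
By \eqref{eq:cauchy}, \eqref{eq:semi} and Minkowski's inequality, the $k$th term in $\lambda_w$ has seminorm at most $C(2\Gamma)^{k-1}$. If $\Gamma>1/4$, then \eqref{eq:geom} gives $[\lambda_w]\le C(4\Gamma)^K$. If $\Gamma\le1/4$, extending the sum to infinity costs at most $C(4\Gamma)^K$ and turns $\lambda_w$ into
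\[
h\mapsto a^\top\{I-\nabla g_w(\zeta)\}^{-1}Hh(\zeta)-a^\top J^{-1}h(0).
\]
Here $|\zeta|\le2|g_w(0)|\le C\Delta$, so $\|\nabla g_w(\zeta)\|\le\min(1/4,C\Delta)$ by \eqref{eq:g}. Also, $\|H-J^{-1}\|\le L\Delta$. By \eqref{eq:semi}, this functional has seminorm at most $C\Delta$. Therefore $[\lambda_w]\le C\{\Delta+(4\Gamma)^K\}$ in both cases, and
\begin{equation}
\label{eq:condvar}
\{\E\,\var(R\mid\cF)\}^{1/2}\le C(\sqrt p/n+2^{-K}).
\end{equation}

\medskip\noindent\emph{Step 4: conclusion.}
With the original $\xi_i$,
\[
a^\top(\theta^*-\bar\theta-\Lambda^*)
=a^\top\{\E(\theta^*\mid\cF)-\bar\theta\}+\{R-\E(R\mid\cF)\}
+a^\top\Big\{J^{-1}\frac1n\sum_i\xi_i(0)-\Lambda^*\Big\}.
\]
The first two terms are bounded by \eqref{eq:condbias} and \eqref{eq:condvar}. Given $\cF$, the third has mean at most $C\beta$ in absolute value and variance at most $CM_1^2|\bar z|^2/n$. Lemma~\ref{lem:pilot} completes the proof.
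\end{proof}

\subsection{Rates under finite, Gevrey and analytic smoothness}

For $\gamma>1$, put $\nu=\min\{n^{1/(2\gamma-1)},(n/p)^{1/(2\gamma-2)}\}$. For $\gamma=1$, put $\nu=n$.

\begin{theorem}
\label{thm:rates}
In each class of Table~\ref{tab:rates}, and for all $p\le cn$, there is an estimator whose bias and remainder are simultaneously at most $C$ times the tabulated quantities.
\end{theorem}

\begin{table}[t]
\centering\small
\caption{Optimal orders of the bias and the remainder. The last column is the range in which the remainder is $o(n^{-1/2})$.}
\label{tab:rates}
\medskip
\begin{tabular}{llll}
\toprule
Class & Bias & Remainder & Range\\
\midrule
$\cC_m$, $m\ge3$ & $\{p\min(1,p/\log n)/n\}^{m/2}$ & $\sqrt p/n+(p/n)^{m/2}$ & $p=o(n^{1-1/m})$\\
$\cG_\gamma$, $\gamma>1$ & $e^{-c\nu}$ & $\sqrt p/n+\exp\{-c(n/p)^{1/(2\gamma-2)}\}$ & $p\le cn/\log^{2\gamma-2}n$\\
$\cG_1$ & $e^{-cn}$ & $\sqrt p/n$ & $p=o(n)$\\
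\bottomrule
\end{tabular}
\end{table}

\begin{proof}
In $\cC_m$, apply Theorem~\ref{thm:main} with $\rho=1$ and $K=\lceil m\log_2n\rceil$. This gives $b\le C(p/n)^{m/2}$, which suffices for $p\ge\log n$. For $p<\log n$, the contributions are smoothed first; see Section~\ref{sup:smooth}.

In $\cG_\gamma$, note that $k!\le2m^{k-2}$ for $2\le k\le m$. So A3 holds for every $m$, with $\rho=1/(Lm^{\gamma-1})$ and with $2^{\gamma-1}L^3$ in place of $L$. Take $m=K=\lfloor c'\nu\rfloor$ for a small constant $c'$. If $p\le cn$ with $c$ small, then $m\ge2$ and $(p+m)/(n\rho^2)$ is as small as Theorem~\ref{thm:main} requires for $b\le2^{1-m}$. Finally, $\exp\{-cn^{1/(2\gamma-1)}\}\le C/n$.
\end{proof}

For fixed $p$, the bias is thus $O\{(n\log n)^{-m/2}\}$ in $\cC_m$. This is already below $n^{-3/2}$ when $m=3$.

\begin{example}
\textbf{Ratio of two means.}
Let $\psi^i=Y_i-\theta X_i$, where the pairs are independent with bounded second moments, $\E Y_i=\bar\theta\,\E X_i$, and $n^{-1}\sum_i\E X_i$ is bounded away from zero. This problem is in $\cG_1$, so the bias is $O(e^{-cn})$.

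No estimator does essentially better. Take $Y_i=1/2$ and $X_i\sim\text{Bernoulli}(x)$ with $x\in[1/2,1]$. The expectation of any estimator is a polynomial $q(x)$ of degree at most $n$. The polynomial $1-2xq(x)$ equals one at zero, so by Chebyshev's extremal inequality its maximum modulus on $[1/2,1]$ is at least $6^{-n-1}$. Hence, the largest bias is at least $6^{-n-1}/2$.
\end{example}

\section{Asymptotic distribution of the estimators}
\label{sec:inference}

For a unit vector $a$, let $s_i=a^\top J^{-1}\psi^i(\bar\theta)$ and $v=n^{-1}\sum_i\E s_i^2$. Thus $v$ is the usual sandwich variance. Let $\hat s_i=a^\top H\psi^i(\theta_0)$, using the pilots from the half that does not contain $i$, and put $\hat v=n^{-1}\sum_i\hat s_i^2$.

\begin{corollary}
\label{cor:wald}
Let $p$ be in the range given by the last column of Table~\ref{tab:rates}, and let $\tilde\theta$ be the estimator of Theorem~\ref{thm:rates}. If $v$ is bounded away from zero and the $s_i$ satisfy Lindeberg's condition, then
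\[
(n/\hat v)^{1/2}a^\top(\tilde\theta-\bar\theta)\stackrel{d}{\longrightarrow}N(0,1).
\]
\end{corollary}

\begin{proof}
The remainder is $o(n^{-1/2})$. Lindeberg's condition gives $(n/v)^{1/2}a^\top\Lambda\to N(0,1)$ in distribution and $\sum_is_i^2/(nv)\to1$ in probability. Conditioning on each half in turn, A3 and Lemma~\ref{lem:pilot} give $n^{-1}\sum_i\E(\hat s_i-s_i)^2\le Cp/n\to0$. So $\hat v/v\to1$ in probability.
\end{proof}

\section{Optimality of the rates}
\label{sec:lower}

By a \emph{problem} we mean one known estimating function together with a family of distributions for the data. The problems below have independent and identically distributed Gaussian observations.

\begin{theorem}
\label{thm:lower}
Fix a class in Table~\ref{tab:rates}, with $L$ sufficiently large. Let $n$ be sufficiently large and $2\le p\le n$. In (a) and (b), the constants in the exponents of the table are replaced by larger ones.
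\begin{enumerate}
\item[(a)] The class contains a problem in which every estimator has, for some distribution, remainder at least $c$ times the tabulated one. The term other than $\sqrt p/n$ is also a lower bound for the root mean squared error of the last coordinate.
\item[(b)] The class contains a problem in which every estimator of $\bar\theta_p$ with mean squared error at most one throughout has, for some distribution, bias at least $c$ times the tabulated one.
\end{enumerate}
Moreover:
\begin{enumerate}
\item[(c)] For every $\kappa>0$ there is an $L$ such that, for all large $n$ and $p=\lceil\kappa n\rceil$, the class $\cG_1$ contains a problem in which every estimator of $\bar\theta_p$ errs, for some distribution, by at least $n^{-1/4}$ with probability at least $1/3$.
\end{enumerate}
\end{theorem}

The proof is in Section~\ref{sup:lower}. Part (a) shows that the ranges in Table~\ref{tab:rates} cannot be widened, apart from the constant in the Gevrey case. In particular, $n^{2/3}$ is the true limit with three derivatives, and each further derivative moves the limit. The bound $(p/n)^{m/2}$ on the error is known (Nemirovski, 2000; Koltchinskii and Zhilova, 2021), and is included because the same argument yields it.

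Part (c) concerns the regime $p/n\to\kappa\in(0,1)$ raised by Kosmidis and Lunardon (2024). By Theorem~\ref{thm:rates}, root-$n$ estimation is possible throughout $\cG_1$ when $\kappa$ is small relative to the constants of the problem. By part (c), no fixed $\kappa$ works for all such constants. Lu (2026) proves a related impossibility result for linear models with $p>n$.

\section{High-dimensional regression settings}
\label{sec:regression}

In this section the pairs $(x_i,y_i)$ are independent and identically distributed, $\E xx^\top\succeq cI$, and $|\bar\theta|\le1$. The distribution of $x$ is unknown, and no sparsity is assumed.

\begin{example}
\textbf{Least-squares projection parameters.}
Let $\psi^i=x_i(y_i-x_i^\top\theta)$, with no linear model assumed. Suppose that $\E y^4\le C$ and $\E(u^\top x)^4\le C$ for unit vectors $u$. Then $M_0$ and $M_1$ are bounded and $M_k=0$ for $k\ge2$, so the problem is in $\cG_1$. Contrasts are estimated at rate $n^{-1/2}$ for $p\le cn$, and Corollary~\ref{cor:wald} applies for $p=o(n)$. For well-conditioned designs, this removes the factor $\log^2n$ from the condition of Chang and Kuchibhotla (2026).
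\end{example}

\begin{example}
\label{ex:glm}
\textbf{Generalized linear models.}
Let $\psi^i=x_is(y_i,x_i^\top\theta)$, and suppose that $x$ is sub-Gaussian, in the sense that $\|u^\top x\|_q\le C\sqrt q$ for all unit $u$ and $q\ge1$. H\"older's inequality gives
\begin{equation}
\label{eq:glm}
M_k\le C^{k+1}k!^{1/2}\sup_{|\theta|\le2}\|\partial_\eta^ks(y,x^\top\theta)\|_4 .
\end{equation}
Take $s(y,\eta)=y-h(\eta)$, where $h'$ is positive and continuous. Then
\[
(\bar\theta-\theta)^\top F(\theta)=\E\big[x^\top(\bar\theta-\theta)\{h(x^\top\bar\theta)-h(x^\top\theta)\}\big]\ge c|\theta-\bar\theta|^2,
\]
which gives A2. To see the inequality, restrict to the event that $|x^\top\theta|$ and $|x^\top\bar\theta|$ are below a large constant. By Cauchy--Schwarz, this loses at most half of $\E\{x^\top(\bar\theta-\theta)\}^2$.

For Poisson regression with $\E y^4\le C$, the supremum in \eqref{eq:glm} is bounded. The problem is in $\cG_1$, and the range is $p=o(n)$. For the logistic function, $|h^{(k)}|\le C^kk!$, so the problem is in $\cG_{3/2}$ and the range is $p\le cn/\log n$. In both cases the model may be misspecified, with $\bar\theta$ the root of $F$.
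\end{example}

\begin{example}
\textbf{Logistic regression.}
If the logistic model is correct, the last logarithm can be removed. Keep $x$ sub-Gaussian. For $\tau\in(0,1]$ and a standard normal $Z$, put
\[
\ell(\eta)=\E(1+e^{\eta+\tau Z})^{-1},\qquad s(y,\eta)=\ell(\eta)\{y-(1-y)e^\eta\}.
\]
Then $s(y,\eta)=(1+e^\eta)\ell(\eta)\{y-h(\eta)\}$. The weight $(1+e^\eta)\ell(\eta)$ lies between $\E e^{-\tau|Z|}$ and $\E e^{\tau|Z|}$, so it is $1+O(\tau)$ uniformly in $\eta$. The contributions are unbiased, and A2 holds as in Example~\ref{ex:glm}. Gaussian integration by parts gives $|\ell^{(k)}|\le\tau^{-k}k!^{1/2}$. By \eqref{eq:glm}, the problem is in $\cG_1$, with $L$ depending on $\tau$.

Taking $\tau=1$ gives root-$n$ estimation of contrasts, with bias $O(e^{-cn})$, for $p\le cn$. For general $\tau$, the term $a^\top\Lambda$ is within $O(\tau n^{-1/2})$, in root mean square, of its counterpart for the likelihood score. If $p=o(n)$, let $\tau\to0$ slowly enough that the remainder is still $o(n^{-1/2})$. The estimator of any contrast is then asymptotically normal, with variance given by the inverse Fisher information.
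\end{example}

\section{Discussion and further work}
\label{sec:discussion}

Table~\ref{tab:rates} gives the optimal bias and the optimal remainder for general estimating functions, jointly in $n$, $p$ and the smoothness. The rates are sharp up to constant factors, and up to the constants in the exponents. They are worst-case rates over a class, so particular problems may be easier. For example, we do not know whether $n/\log n$ is the true limit for misspecified logistic regression.

When $p$ is proportional to $n$, we obtain root-$n$ consistency but not a limiting distribution, and we have not identified the best constant in $p\le cn$. For large $p$, the bounds on $M_k$ suit random covariates and typically fail for fixed designs. The tuning requires knowledge of the class.

Three practical matters are also unresolved. The pilots of Lemma~\ref{lem:pilot} come from a search over nets, which takes exponential time in $p$, although any pilots with the stated accuracy can replace them. Unlike implicit RB$M$-estimation, the method does not come with a penalized objective. Finally, its finite-sample performance has not been assessed numerically.

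\setcounter{section}{0}
\renewcommand{\thesection}{S\arabic{section}}
\section*{Supplementary material}

\section{Proof of Lemma~\ref{lem:pilot}}
\label{sup:pilot}

The construction combines truncated means (compare Catoni, 2012) with nested confidence sets, as in Devroye et al.\ (2016). Let $s$ range over those of $1,1/2,1/4,\dots$ that are at least $C_0(p/n)^{1/2}$, where $C_0\ge1$ is a large constant. If there are none, any bounded pilots will do. Let $\mathcal N_s$ be a maximal $s$-separated subset of $\Theta$, and let $\theta_{(s)}$ be the point of $\mathcal N_s$ nearest to $\theta$, with ties broken in a fixed order. Let $U$ be a $1/4$-net of the unit sphere with at most $9^p$ points.

For $\vartheta\in\mathcal N_s$ and $u,v\in U$, let $T_s(\vartheta,u)$ and $T_s(\vartheta,u,v)$ be the averages over $i$ of $u^\top\psi^i(\vartheta)$ and $-u^\top\nabla\psi^i(\vartheta)v$, with each term clipped to $[-1/s,1/s]$. Clipping changes the expectation of an average by at most $L^2s$. Call an average \emph{accurate} if it is within $(L^2+1)s$ of its unclipped expectation. By Bernstein's inequality, each is accurate except with probability $2e^{-cns^2}$.

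Let $S_s$ be the set of pairs $(\theta,A)$ with $\theta\in\Theta$, $\|A\|\le L$ and $\|A^{-1}\|\le L$ such that
\[
\max\big\{|T_s(\theta_{(s)},u)|,\ |T_s(\theta_{(s)},u,v)-u^\top Av|\big\}\le(L^2+2L+2)s\qquad(u,v\in U).
\]
Choose $(\theta_0,A_0)$ measurably from the last non-empty set among $S_1$, $S_1\cap S_{1/2},\dots$, or take $(0,I)$ if $S_1$ is empty. Put $H=A_0^{-1}$.

If the averages at $\bar\theta_{(s)}$ are accurate, then $(\bar\theta,J)\in S_s$, by A1 and A3. If $(\theta,A)\in S_s$ and the averages at $\theta_{(s)}$ are accurate, then $|F(\theta_{(s)})|$ and $\|A+\nabla F(\theta_{(s)})\|$ are at most $Cs$. By A1--A3, it follows that
\begin{equation}
\label{eq:pilot}
|\theta-\bar\theta|+\|A-J\|\le C_2s
\end{equation}
for a constant $C_2\ge1$ depending only on $L$.

Let $E_s$ be the event that all averages at points of $\mathcal N_s$ within $(2C_2+1)s$ of $\bar\theta$ are accurate. There are at most $(4C_2+3)^p$ such points, so $E_s$ fails with probability at most $e^{-cns^2}$ if $C_0$ is large. On $\bigcap_{s'\ge s}E_{s'}$, the set $\bigcap_{s'\ge s}S_{s'}$ contains $(\bar\theta,J)$, and hence also $(\theta_0,A_0)$. Every element of that set satisfies \eqref{eq:pilot}, by induction on the scale. Indeed, \eqref{eq:pilot} at scale $2s$ places $\theta_{(s)}$ within $(2C_2+1)s$ of $\bar\theta$, and this is automatic for $s=1$.

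So the error of $(\theta_0,A_0)$ exceeds $C_2s$ with probability at most $Ce^{-cns^2}$, and it is always bounded. Integrating this tail bound and using $\|I-HJ\|\le L\|A_0-J\|$ proves the lemma. \qed

\section{Proof of Theorem~\ref{thm:rates} for $\cC_m$ and $p<\log n$}
\label{sup:smooth}

We use a smoothing operator of Jackson type. Put $\omega=c_1(n\log n)^{1/2}$ for a small constant $c_1$. Let $X_1,\dots,X_p$ be independent with density proportional to $\{\sin(x/(2m))/x\}^{2m}$. This density has a finite $m$th moment and a Fourier transform supported in $[-1,1]$. Then $X=\sqrt p\,(X_1,\dots,X_p)/\omega$ has $\|X\|_m\le Cp/\omega$, and its characteristic function is supported in the ball of radius $\omega$.

Let $\chi$ be a fixed smooth function of $|\theta|^2$ that equals one near $\Theta$ and vanishes for $|\theta|\ge3/2$. Define
\[
\psi^i_\omega(\theta)=\sum_{l=1}^m(-1)^{l+1}\binom ml\E_X(\chi\psi^i)(\theta+lX).
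\]
On $\Theta$, the difference $\psi^i-\psi_\omega^i$ is, up to sign, the mean of an $m$th difference of $\chi\psi^i$ with step $X$. By Minkowski's inequality, for $k\le m$ we have $M_k(\psi_\omega)\le C$ and, with the supremum restricted to $\Theta$,
\begin{equation}
\label{eq:jackson}
M_k(\psi_\omega-\psi)\le C(p/\omega)^{m-k}.
\end{equation}
For $k>m$, move $k-m$ derivatives onto the density of $lX$. By Bernstein's inequality for band-limited functions, each directional derivative multiplies its $L^1$ norm by at most $\omega$. So $M_k(\psi_\omega)\le C\omega^{k-m}$.

Take $\rho=(\log\omega)/\omega$. For $k>m\ge3$,
\[
\omega^{k-m}\rho^{k-2}/k!=\omega^{2-m}(\log\omega)^{k-2}/k!\le\omega^{3-m}\le1 .
\]
Thus $\psi_\omega$ satisfies A3 to every order, with a constant that does not depend on $c_1$. For large $n$, \eqref{eq:jackson} gives A1 with $\beta\le C(p/\omega)^m$, and A2 with $2L$ in place of $L$. Also, $n\rho^2\ge(\log n)/(4c_1^2)$.

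Apply Theorem~\ref{thm:main} to $\psi_\omega$, with both the Taylor order and $K$ equal to $\lceil m\log_2n\rceil$. For small $c_1$, this gives
\[
b\le C(p/\omega)^m+2n^{-m}\le C\{p^2/(n\log n)\}^{m/2}.
\]
By \eqref{eq:jackson}, the contrasts of the linear terms for $\psi_\omega$ and $\psi$ differ in root mean square by at most $C\{n^{-1/2}(p/\omega)^{m-1}+(p/\omega)^m\}\le C/n$. \qed

\section{Proof of Theorem~\ref{thm:lower}}
\label{sup:lower}

Let $d=p-1$, let $Y_1,\dots,Y_n$ be independent $N_d(\mu,\sigma^2I)$ with $|\mu|\le1/2$, and take
\[
\psi^i(x,\tau)=(Y_i-x,\ f(x)-\tau),\qquad \bar\theta=(\mu,f(\mu)).
\]
Suppose that $|f(\mu)|\le1/2$ and that the derivatives of $f$ obey the bounds of a class on $\{|x|\le2\}$. Then the problem is in that class, with a larger $L$ that depends also on $\sigma$. The last coordinate of $\Lambda$ is $\nabla f(\mu)^\top(\bar Y-\mu)$. Let $T$ be an estimator of $f(\mu)$. We take $\sigma=1$ except in part (c).

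\paragraph{The term $\sqrt p/n$.}
Take $f(x)=|x|^2$, and give the coordinates of $\mu$ independent values $\pm1/(2\sqrt n)$ with equal probabilities. The remainder is $T+|\mu|^2-2\mu^\top\bar Y$, and $|\mu|^2$ is constant. So its mean square is at least
\[
4\,\E\,\var(\mu^\top\bar Y\mid Y)=\frac dn\,\E\{\bar Y_1^2\operatorname{sech}^2(\sqrt n\,\bar Y_1/2)\}=\frac{cd}{n^2},
\]
because the law of $\sqrt n\,\bar Y_1$ does not depend on $n$.

\paragraph{A bound on the bias.}
Fix an integer $1\le k\le n$, and put $r=(k/n)^{1/2}/10$ and $S=(\E_0T^2)^{1/2}$. The likelihood ratio of $\mu$ to $0$ has an orthogonal Hermite expansion. Its $l$th term is a homogeneous polynomial of degree $l$ in $\mu$, with second moment $(n|\mu|^2)^l/l!$. So, on $|\mu|\le r$, the function $\E_\mu T$ differs from a polynomial of degree less than $k$ by at most
\[
S\Big\{\sum_{l\ge k}\frac{(k/100)^l}{l!}\Big\}^{1/2}\le S(e/100)^{k/2}\le6^{-k}S .
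\]
Suppose that points $\mu_j$ in that ball carry coefficients $\lambda_j$, with $\sum_j|\lambda_j|=1$, that annihilate all such polynomials. If $\sum_j\lambda_jf(\mu_j)=h$, then
\begin{equation}
\label{eq:lower}
\max_j|\E_{\mu_j}T-f(\mu_j)|\ge h-6^{-k}S .
\end{equation}
Under the hypothesis of part (b), $S\le2$.

\paragraph{Bump functions.}
We use a dimension count, as in Newman and Shapiro (1964). Let $k\ge d$. Polynomials of degree less than $k$ form a space of dimension less than $(6k/d)^d$. Put $s=rd/(12k)=d/(120\sqrt{nk})$. A maximal $2s$-separated set $\{\mu_j\}$ in the ball, chosen to contain $0$, has at least $(6k/d)^d$ points. So suitable coefficients $\lambda_j$ exist. Let
\[
f(x)=\sum_j\operatorname{sign}(\lambda_j)\,\chi(x-\mu_j),
\]
where $\chi$ is radial, supported in $|x|\le s$, and has height $h=\chi(0)$. Then \eqref{eq:lower} holds, and $\nabla f(\mu_j)=0$.

For $\cG_\gamma$ with $\gamma>1$, put $\alpha=1/(\gamma-1)$ and take $\chi(x)=\exp(-t^{-\alpha})$ where $t=s-|x|^2/s>0$, and zero elsewhere. Then $h=\exp(-s^{-\alpha})$. A complex shift of size at most $\varepsilon t$ along a real unit direction changes $t$ by at most $3\varepsilon t$. For small $\varepsilon=\varepsilon(\alpha)$, Cauchy's estimate therefore bounds the $l$th directional derivative by
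\[
l!\,(\varepsilon t)^{-l}\exp(-t^{-\alpha}/2)\le C^l\,l!^\gamma .
\]
Polarization extends this to mixed derivatives, at the cost of a factor $e^l$. For $\cC_m$, take $\chi(x)=s^m\chi_1(x/s)$, where $\chi_1$ is the preceding function with $s=\alpha=1$. Then $h=s^m/e$.

Take $k=d$, and let $\mathcal R$ be the largest root mean squared error at the points $\mu_j$. Since $S\le\mathcal R+h$, inequality \eqref{eq:lower} gives $\mathcal R\ge5h/7$. The linear term vanishes at these points, so the same bound holds for the remainder. Together with the quadratic example, this proves (a).

For (b) in $\cC_m$, take $k=\max(d,\lceil m\log n\rceil)$. Then $6^{-k}S\le h/2$ for large $n$, and $h$ has the tabulated order. For (b) in $\cG_\gamma$ with $\gamma>1$, take $k=d$. Then $h\ge e^{-C\nu}$ and $6^{-k}S\le h/2$, provided that $d\ge C'n^{1/(2\gamma-1)}$ for a large constant $C'$.

\paragraph{A cosine function.}
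In the remaining cases of (b), including $\gamma=1$, the quantity $\nu$ has the order of $k=\lceil n^{1/(2\gamma-1)}\rceil$. Take $f(x)=e^{-k}\cos(\omega x_1)$ with $\omega=\pi k/r\le10\pi k^\gamma$. Its $l$th derivative is at most $e^{-k}\omega^l\le(10\pi\gamma^\gamma)^ll!^\gamma$. Apply \eqref{eq:lower} with $\mu_j=(jr/k,0,\dots,0)$ and $\lambda_j=(-1)^j\binom kj2^{-k}$ for $0\le j\le k$. The bias is at least $e^{-k}-2\cdot6^{-k}\ge e^{-k}/2$.

\paragraph{Part (c).}
We draw $f$ at random and use a second-moment calculation for a planted tensor, as in Montanari et al.\ (2015). Let $v$ be uniform on $\{\pm d^{-1/2}\}^d$, and put $\mu=v/2$ and $k=\lceil(\log d)/12\rceil$. Let $W$ be a tensor of order $k$ with independent $N(0,1/d)$ entries, and let $\delta$ be $0$ or $1/4$ with equal probabilities. Set
\[
B=W+\delta v^{\otimes k},\qquad f(x)=8^{-k}\langle B,x^{\otimes k}\rangle .
\]
A union bound over $1/(2k)$-nets shows that $\|B\|\le Ck$ with probability tending to one. On that event and for $|x|\le2$, we have $\|\nabla^lf(x)\|\le Ck\,4^{-k}k^l\le l!/2$ for large $d$, because $k^l\le e^kl!$. The problem is then in $\cG_1$.

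Let $v$ and $v'$ be independent draws from the posterior of $v$ given $Y$ alone, and put $Q=v^\top v'$. The $\chi^2$ divergence of the law of $(Y,B)$ under $\delta=1/4$ from its law under $\delta=0$ equals $\E\exp(dQ^k/16)-1$. Unconditionally, $Q$ is an average of $d$ independent signs with mean $\E\tanh^2(\lambda^2+\lambda Z)\le\lambda^2+\lambda^4$, where $\lambda^2=n/(4\sigma^2d)$ and $Z$ is standard normal. Choose $\sigma=\sigma(\kappa)$ so that this mean is at most $\varepsilon=e^{-13}/2$.

On $|Q|\le2\varepsilon$, we have $d|Q|^k\le d^{-1/12}$. For $|t|>2\varepsilon$, Hoeffding's inequality gives $\Pr(Q=t)\le e^{-dt^2/8}$. Since $|t|^k\le t^2$, these values contribute at most $(d+1)e^{-d\varepsilon^2/4}$. So the divergence tends to zero, and every rule based on $(Y,B)$ misidentifies $\delta$ with probability at least $1/2-o(1)$.

Now $f(\mu)=16^{-k}(\delta+\langle W,v^{\otimes k}\rangle)$, and the inner product is $N(0,1/d)$. When it is below $1/16$ in absolute value, an estimate with error below $16^{-k-1}$ identifies $\delta$. Hence, every estimator $T(Y,B)$ errs by at least $16^{-k-1}$ with probability at least $1/2-o(1)$. This applies to the estimator that minimizes that probability given $B$. So there is a $B$ with $\|B\|\le Ck$ for which the conditional probability is at least $1/3$ for every estimator. Given $B$ and $\mu$, the $Y_i$ are still independent $N_d(\mu,\sigma^2I)$. Finally, $16^{-k-1}\ge n^{-1/4}$ for large $n$, because $(\log16)/12<1/4$. \qed

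\section{Implementation}
\label{sup:compute}

The average in \eqref{eq:estimator} can be approximated by colour coding (Alon et al., 1995).

\begin{proposition}
Under the conditions of Theorem~\ref{thm:main}, for every $B\ge1$ there is a Monte Carlo version $\theta^*_B$ with $\E\theta^*_B=\E\theta^*$ and $\E|\theta^*_B-\theta^*|^2\le C^K/B$. Given the pilots, it takes $B\,3^K$ times a polynomial in $n,p,m,K$ arithmetic operations and evaluations of the $\phi^i$.
\end{proposition}

\begin{proof}
The polynomial $Q(w)=P_K(g_w)$ has degree at most $K$. Give each observation $i$ an independent uniform colour $c(i)\in\{1,\dots,K\}$. For a set $A$ of colours, let $q_A$ be the coefficient of $\prod_{l\in A}x_l$ in $Q(x_{c(1)},\dots,x_{c(n)})$. A given set of $d$ observations receives distinct colours with probability $\pi_d=K!/\{(K-d)!\,K^d\}\ge e^{-K}$. So $\sum_Aq_A/\pi_{|A|}$ has mean $\E_wQ$ given the data. Define $\theta_B^*$ by averaging over $B$ colourings and adding $\theta_0$.

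Each $q_A$ is affine in every $\phi^i$, so by W2 its second moment may be computed with Gaussian $\xi_i$. It is also a Fourier coefficient of $Q$ on the torus $|x_l|=1$. Fix weights of modulus one. The means then contribute at most $C(\beta+|\bar z|)$ to $|g_w(0)|$ and at most $C$ to $\|\nabla g_w\|$, and the Gaussian terms are bounded as in Step 1. So Lemma~\ref{lem:fixed} applies with a $\Gamma$ satisfying $\|\Gamma\|_{2K}\le C$. Hence $\|q_A\|_2\le C^K$, which gives the bound on the Monte Carlo error.

By inclusion and exclusion, $q_A$ is a signed sum of the homogeneous part of $Q$ of degree $|A|$, evaluated at the indicators of $\{i:c(i)\in A'\}$ for $A'\subseteq A$. Each such value follows from the recursion for the $z_k$ and univariate interpolation.
\end{proof}

The remainders in Table~\ref{tab:rates} are attained with $m$ and $K$ of order at most $\log n$, and then a polynomial number of colourings suffices. The exponentially small biases require larger $K$.

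\section*{References}
\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
\item Alon, N., R. Yuster, and U. Zwick (1995). Color-coding. \emph{Journal of the ACM} 42, 844--856.
\item Bonhomme, S., K. Jochmans, W. K. Newey, and M. Weidner (2026). Higher-order Neyman orthogonality in moment-condition models. arXiv:2605.10842.
\item Catoni, O. (2012). Challenging the empirical mean and empirical variance: a deviation study. \emph{Annales de l'Institut Henri Poincar\'e, Probabilit\'es et Statistiques} 48, 1148--1185.
\item Chang, W. and A. K. Kuchibhotla (2026). Sharp debiasing for smooth functional estimation in Banach spaces. arXiv:2604.01470.
\item Devroye, L., M. Lerasle, G. Lugosi, and R. I. Oliveira (2016). Sub-Gaussian mean estimators. \emph{The Annals of Statistics} 44, 2695--2725.
\item Firth, D. (1993). Bias reduction of maximum likelihood estimates. \emph{Biometrika} 80, 27--38.
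\item Hall, P. and M. A. Martin (1988). On bootstrap resampling and iteration. \emph{Biometrika} 75, 661--671.
\item Koltchinskii, V. and M. Li (2023). Functional estimation in high-dimensional and infinite-dimensional models. arXiv:2310.16129.
\item Koltchinskii, V. and M. Zhilova (2021). Efficient estimation of smooth functionals in Gaussian shift models. \emph{Annales de l'Institut Henri Poincar\'e, Probabilit\'es et Statistiques} 57, 351--386.
\item Kosmidis, I. and N. Lunardon (2024). Empirical bias-reducing adjustments to estimating functions. \emph{Journal of the Royal Statistical Society, Series B} 86, 62--89. arXiv:2001.03786.
\item Lin, L., F. Su, W. Mou, P. Ding, and M. J. Wainwright (2024). When is it worthwhile to jackknife? Breaking the quadratic barrier for $Z$-estimators. arXiv:2411.02909.
\item Liu, N., C. Li, Y. Gu, and L. Liu (2026). Stabilized higher-order influence functions: statistical theory of a class of bilinear forms. arXiv:2607.04743.
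\item Lu, J. (2026). Optimal linear functional estimation for proportionally high-dimensional linear models. arXiv:2610.06875.
\item Montanari, A., D. Reichman, and O. Zeitouni (2015). On the limitation of spectral methods: from the Gaussian hidden clique problem to rank-one perturbations of Gaussian tensors. \emph{Advances in Neural Information Processing Systems} 28.
\item Mossel, E., R. O'Donnell, and K. Oleszkiewicz (2010). Noise stability of functions with low influences: invariance and optimality. \emph{Annals of Mathematics} 171, 295--341.
\item Nemirovski, A. (2000). Topics in non-parametric statistics. In \emph{Lectures on Probability Theory and Statistics (Saint-Flour, 1998)}. Springer.
\item Newman, D. J. and H. S. Shapiro (1964). Jackson's theorem in higher dimensions. In \emph{On Approximation Theory}. Birkh\"auser.
\item Robins, J., L. Li, E. Tchetgen Tchetgen, and A. van der Vaart (2008). Higher order influence functions and minimax estimation of nonlinear functionals. In \emph{Probability and Statistics: Essays in Honor of David A. Freedman}, 335--421. IMS.
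\item Sch\"afer, F. (2024). M\"obius inversion and the iterated bootstrap. arXiv:2408.05826.
\item Stefanski, L. A. (1989). Unbiased estimation of a nonlinear function of a normal mean with application to measurement error models. \emph{Communications in Statistics: Theory and Methods} 18, 4335--4358.
\item Sur, P. and E. J. Cand\`es (2019). A modern maximum-likelihood theory for high-dimensional logistic regression. \emph{Proceedings of the National Academy of Sciences} 116, 14516--14525.
\item Vershynin, R. (2018). \emph{High-Dimensional Probability}. Cambridge University Press.
\item Withers, C. S. and S. Nadarajah (2010). Nonparametric estimates of low bias. arXiv:1008.0127.
\item Zhang, Y., L. Liu, and Z. Zhang (2026). Higher-order debiased estimators for general treatment models. arXiv:2606.01706.
\item Zhou, F., P. Li, and C.-H. Zhang (2021). High-order statistical functional expansion and its application to some nonsmooth problems. Preprint.
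\end{list}

\end{document}
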